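\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Arithmetic purity in arbitrary dimension]{Arithmetic purity of strong approximation over bases of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semi-simple group scheme, or more generally a smooth affine group scheme with connected perfect fibres, over an irreducible scheme of dimension $d$ which is of finite type over $\Z$ or over a field. We prove that if a group of sections of $G$ satisfies strong approximation, then it still does so after any closed subset of codimension $\geq d+1$ is removed from $G$. The bound $d+1$ is optimal, and there is no assumption on isotropy or on the characteristic. For $d=1$ we obtain arithmetic purity over all global fields and over function fields of curves over arbitrary fields. We deduce corresponding results for homogeneous spaces with arbitrary stabilizers.
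\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Removing a divisor from a variety can destroy strong approximation, as the inclusion $\mathbb G_m\subset\mathbb G_a$ shows. Wittenberg \cite[Question 2.11]{Wit} asked whether strong approximation for a smooth variety over a number field survives the removal of a closed subset of codimension at least $2$. When it does, the variety is said to satisfy \emph{arithmetic purity}.

The case of affine space is due to Wei \cite{Wei} and to Cao and Xu \cite{CX}. Cao, Liang and Xu \cite[Theorem 1.1]{CLX} proved arithmetic purity for quasi-split semi-simple simply connected groups. Cao and Huang \cite{CH} extended this to isotropic simple groups and, off the Archimedean places, to simple groups which contain a suitable three-dimensional subgroup, such as spin groups. Cao, Huang and Zhang \cite{CHZ} treated affine quadrics off a single place, and Wei, Xu and Zhu \cite{WXZ} treated toric varieties with constant global sections. Boughattas \cite{Bou} proved purity for homogeneous spaces of semi-simple groups over the function field of a complex curve.

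All these results concern sections of a scheme over a base of dimension one, and this is the origin of the number $2$. Over a base $B$ of dimension $d$, such as the spectrum of a finitely generated ring, a section can be expected to miss a closed subset of codimension $d+1$. Write $|B|$ for the set of closed points of $B$ and $\hO_x$ for the complete local ring at $x$.

\begin{ques}\label{question}
Let $B$ be irreducible of dimension $d$ and of finite type over $\Z$ or over a field. Let $G$ be a semi-simple group scheme over $B$ such that $G(B)$ is dense in $\prod_{x\in|B|}G(\hO_x)$. If $U\subset G$ is open and $\codim(G\setminus U,G)\geq d+1$, is $U(B)$ dense in $\prod_{x\in|B|}U(\hO_x)$?
\end{ques}

We show that the answer is always yes, and that $G(B)$ may be replaced by any dense subgroup. By a \emph{perfect $B$-group} we mean a smooth affine group scheme whose geometric fibres are connected, of constant dimension $n\geq1$, and equal to their commutator subgroups. A subset of $G(B)$ is \emph{residually dense} if it maps onto $\prod_{x\in\Sigma}G(\kappa(x))$ for every finite set $\Sigma\subset|B|$, where $\kappa(x)$ is the residue field.

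\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $B$ be a scheme of finite type over $\Z$ or over a field, $G$ a perfect $B$-group of relative dimension $n$, and $\Gamma\subset G(B)$ a residually dense subgroup. Let $Z\subset G$ be closed and $U=G\setminus Z$.
\begin{enumerate}
\item There is $\gamma\in\Gamma$ with $\dim\gamma^{-1}(Z)\leq\max(0,\dim Z-n)$.
\item If $\dim Z<n$ and $U(\kappa(x))\neq\emptyset$ for all $x\in|B|$, then $\Gamma\cap U(B)\neq\emptyset$.
\item If $\dim Z<n$ and $\Gamma$ is dense in $\prod_{x\in|B|}G(\hO_x)$, then $\Gamma\cap U(B)$ is dense in $\prod_{x\in|B|}U(\hO_x)$.
\end{enumerate}
\end{thm}

For $B$ irreducible of dimension $d$, the condition $\dim Z<n$ means that $\codim(Z,G)\geq d+1$. Part (1) covers the smaller codimensions. It is an analogue, for abstract groups of sections, of Kleiman's theorem on general translates \cite{Kle}. The theorem applies to split simply connected groups over all finitely generated rings. It also applies to the groups in Weisfeiler's strong approximation theorem \cite{Weis}, which may be thin or anisotropic. We recall these cases in \S\ref{s:ex}, where we also show that $d+1$ cannot be replaced by $d$ and that perfectness cannot be dropped.

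For $d=1$ the method also allows approximation at Archimedean places. This gives the following statement, which contains \cite[Theorem 1.1]{CLX}.

\begin{thm}[Theorem \ref{fields}]\label{intro2}
Let $k$ be a number field or the function field of a curve over an arbitrary field, and let $S\neq\emptyset$ be a finite set of places of $k$. If a perfect $k$-group $G$ satisfies strong approximation off $S$, then so does every open subset $U\subset G$ with $\codim(G\setminus U,G)\geq2$.
\end{thm}

Over a global field of any characteristic, the hypothesis holds for a semi-simple simply connected group as soon as $\prod_{v\in S}G'(k_v)$ is non-compact for every $k$-simple factor $G'$. This is the theorem of Kneser, Platonov, Margulis and Prasad (see \cite{PR}, \cite{Pra}). In Theorem \ref{homog} we deduce versions of both theorems for homogeneous spaces, with no condition on the stabilizers.

The proofs in \cite{CLX} and \cite{CH} use fibrations whose fibres are affine spaces or orbits of subgroups, combined in \cite{CH} with the affine sieve. We argue instead with random sections. If $Z$ has codimension $c$, then $N$ translates of $Z$ lie on a hypersurface whose degree and logarithmic height are about $N^{1/c}$. Functions of this size can separate only about $N^{d/c}$ points of $B$, which is much less than $N$ when $c>d$. It follows that a point where a random section meets $Z$ usually lies on a hypersurface of $B$ built from \emph{other} random sections. This allows an induction on the dimension (Proposition \ref{large}). A second use of the same idea counts, with exponent $d/c+\varepsilon$, the closed points at which a random section is unusually likely to meet $Z$ (Proposition \ref{small}).

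Several ingredients come from elsewhere. The division of the closed points into three ranges follows the pattern of Ekedahl's sieve \cite{Eke}. The auxiliary polynomials come from Siegel's lemma, the counting of separating functions is as in \cite{RBG}, and the symmetry argument is the ``leave-one-out'' argument of statistics. Becker and Breuillard \cite{BB} proved uniform exponential anti-concentration on subvarieties for random walks on semi-simple groups. We need a weaker rate, but for all perfect groups in all characteristics, and we derive it in \S\ref{s:escape} from the finitary Gromov theorem of Shalom and Tao \cite{ST}.

\section{Notation and terminology}

Throughout, $\Lambda$ is either $\Z$ or a field, and $B$ is a scheme of finite type over $\Lambda$. For $x\in B$ we denote by $\bar x$ a geometric point above $x$, and by $\dim x$ the dimension of $\overline{\{x\}}$. This number does not change if $B$ is replaced by a locally closed subscheme containing $x$. In particular, residual density is preserved by restriction to such subschemes. We recall that dimensions add along dominant morphisms of integral $\Lambda$-schemes of finite type. On such a scheme of dimension $e$, every component of the zero set of a non-zero function has dimension $e-1$. If $\Lambda$ is $\Z$ or a finite field, the closed points have finite residue fields, and only finitely many of them have a residue field of given size. We put $\dim\emptyset=-\infty$.

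Let $G$ be a perfect $B$-group. A subgroup of $G(B)$ is \emph{dense at $x$} if its image in $G_{\bar x}$ is Zariski dense. If $B$ is integral then, after shrinking $B$, there is a closed embedding $G\subset\SL_{m,B}$. By a polynomial on $G$ we then mean a polynomial in the $m^2$ matrix entries. It is \emph{non-zero on $G_x$} if it does not vanish identically on $G_{\bar x}$.

The degree of a closed subset $V$ of affine space over an algebraically closed field is the sum of the degrees of its irreducible components. We use the B\'ezout inequality $\deg(V\cap V')\leq\deg V\deg V'$ and the following standard companions (see \cite{Hei}).
\begin{itemize}
\item[-] An irreducible $V$ is cut out by polynomials of degree $\leq\deg V$.
\item[-] A subset cut out in $V$ by any number of polynomials of degree $\leq D$, with $D\geq1$, has degree at most $D^{\dim V}\deg V$. In particular $V$ has at most $q^{\dim V}\deg V$ points with coordinates in $\F_q$.
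\end{itemize}

\begin{lem}\label{points}
Let $G\subset\SL_m$ be a perfect group of dimension $n$ over a field $\kappa$, and let $V\subsetneq G_{\bar\kappa}$ be closed. If $\kappa$ is infinite or $|\kappa|>2^n\deg V$, then $G(\kappa)\not\subset V$.
\end{lem}

\begin{proof}
The group $G$ is unirational by \cite[Proposition A.2.11]{CGP}, which settles the infinite case. For $\kappa=\F_q$, use
\begin{equation}\label{nori}
|G(\F_q)|\geq(q-1)^n\geq(q/2)^n
\end{equation}
from \cite[Lemma 3.5]{Nor}.
\end{proof}

\begin{lem}\label{zariski}
A residually dense subgroup $\Gamma\subset G(B)$ is dense at every non-closed point $y\in B$.
\end{lem}

\begin{proof}
We may assume that $B$ is integral and affine with generic point $y$, and that $G\subset\SL_{m,B}$. Suppose that a polynomial $F$ with coefficients in $\cO(B)$ is non-zero on $G_y$ and vanishes on $\Gamma$. After shrinking $B$, it is non-zero on every fibre. But it vanishes on $G(\kappa(x))$ for each of the infinitely many closed points $x$. This contradicts Lemma \ref{points}.
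\end{proof}

If $k$ is the function field of a curve over a field $\Lambda$, its places are those trivial on $\Lambda$. For such a field, or for a number field, $\A_k^S$ denotes the ad\`eles without $S$-components. A variety $X$ satisfies \emph{strong approximation off $S$} if $X(k)$ is dense in $X(\A_k^S)$.

All random variables take finitely many values. A probability measure $\mu$ on a group is an \emph{$l$-measure} if it is symmetric, $\mu(1)>0$, and each of its non-zero values is at least $1/l$. We write $A^r$ for the set of products of $r$ elements of $A$.

\section{Escape from hypersurfaces in perfect groups}\label{s:escape}

In this section $G\subset\SL_m$ is a perfect group of dimension $n$ and degree at most $l$ over an algebraically closed field. We fix an $l$-measure $\mu$ on $G$ whose support $A$ generates a Zariski dense subgroup. Our aim is the following estimate. Its uniformity in the field, in $G$ and in $\mu$ will be essential.

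\begin{prop}\label{escape}
For every $K\geq1$ there is $t_0=t_0(m,l,K)$ with the following property. If $t\geq t_0$ and $F$ is a polynomial of degree $\leq t^K$ which is non-zero on $G$, then $\mu^{*t}(\{F=0\})\leq t^{-K}$.
\end{prop}

\begin{lem}\label{normal}
The normal closure in $G$ of a connected closed subgroup $J$ is generated by at most $n$ conjugates $gJg^{-1}$ with $g\in A^n$.
\end{lem}

\begin{proof}
Assume $J\neq1$ and put $g_1=1$. The group $J_i$ generated by the conjugates of $J$ by $g_1,\dots,g_i$ is closed and connected. If it is not normal, some $a\in A$ fails to normalize it. Then $ag_jJ(ag_j)^{-1}\not\subset J_i$ for some $j\leq i$, and we put $g_{i+1}=ag_j$. The dimension increases at each step.
\end{proof}

We use \cite[Theorem 1.8]{ST} in the following form. For every $K$ there is $r(K)$ such that a group generated by a finite symmetric set $A\ni1$ is virtually nilpotent if $|A^r|\leq r^K$ for a single $r\geq r(K)$.

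\begin{lem}\label{isoper}
Put $\theta=(2n)^{-n-1}$, and let $r$ be large in terms of $m,l,K$. Let $V\subsetneq G$ be an irreducible closed subset of degree $\leq r^K$, and let $\Omega$ be the set of its left translates. For every $\Phi\subset\Omega$ with $1\leq|\Phi|\leq r^K$ there is $a\in A$ such that $|a\Phi\setminus\Phi|\geq\theta|\Phi|/r$.
\end{lem}

\begin{proof}
Suppose not. Then
\begin{equation}\label{folner}
|g\Phi\setminus\Phi|<\theta|\Phi|\qquad\text{for all }g\in A^r.
\end{equation}
Let $G_0$ be the identity component of the kernel of the action of $G$ on $\Omega$. Since $V\neq G$, we have $G_0\neq G$.

We claim that a connected closed subgroup $J\not\subset G_0$ moves at least $|\Phi|/(2n)$ elements of $\Phi$. The normal closure of $J$ acts non-trivially on the transitive $G$-set $\Omega$, so it has no fixed point. Let $g_1,\dots,g_n\in A^n$ be given by Lemma \ref{normal}. For each $y\in\Phi$, some $g_i^{-1}y$ is moved by $J$. If $J$ moves $s$ elements of $\Phi$, then (\ref{folner}) gives $|\Phi|\leq n(s+\theta|\Phi|)$. This proves the claim.

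Let $\Psi\subset\Phi^n$ be the set of tuples whose stabilizer has identity component $G_0$. Choose the entries of a tuple one at a time. As long as the identity component of the stabilizer differs from $G_0$, at least $|\Phi|/(2n)$ choices of the next entry lower its dimension. Hence
$$|\Psi|\geq(2n)^{-n}|\Phi|^n=2n\theta|\Phi|^n.$$
By (\ref{folner}), every $g\in A^r$ maps at least half of $\Psi$ into $\Phi^n$. Let $\bar A$ be the image of $A$ in $G/G_0$. By double counting, some $y\in\Psi$ is mapped into $\Phi^n$ by at least half of the elements of $\bar A^r$.

The stabilizer of $y$ is cut out in $G$ by polynomials of degree $\leq r^K$, so it has at most $lr^{nK}$ components. Therefore
$$|\bar A^r|\leq2lr^{nK}|\Phi|^n\leq r^{2nK+1}.$$
By the theorem of Shalom and Tao, $\bar A$ generates a virtually nilpotent group. This group is dense in the connected group $G/G_0$, which is therefore nilpotent. But $G/G_0$ is perfect and non-trivial, a contradiction.
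\end{proof}

\begin{proof}[Proof of Proposition \ref{escape}]
Below, ``large'' means large in terms of $m,l,K$.

Step 1. We show that for every $K$, every large $t$ and every irreducible $V\subsetneq G$ of degree $\leq t^K$, independent elements $w,w'$ of law $\mu^{*t}$ satisfy
\begin{equation}\label{collision}
\Prob(wV=w'V)\leq t^{-K}.
\end{equation}
This is the classical passage from isoperimetry to return probabilities. Keep the notation of Lemma \ref{isoper}. Let $f\geq0$ be a function on $\Omega$ supported on at most $r^K$ points. Applying the lemma to the level sets of $f^2$, and then the Cauchy--Schwarz inequality, we get
$$\frac\theta r\|f\|_2^2\leq\sum_{a\in A}\|af^2-f^2\|_1\leq2\|f\|_2\sum_{a\in A}\|af-f\|_2.$$
So $\|af-f\|_2\geq\theta\|f\|_2/(2lr)$ for some $a\in A$.

Let $\nu$ be a probability measure on $\Omega$ with $\|\nu\|_2^2\geq4r^{-K}$, and take $f=\max(\nu-r^{-K},0)$. Then $\|f\|_2^2\geq\|\nu\|_2^2-2r^{-K}\geq\|\nu\|_2^2/2$ and $\|a\nu-\nu\|_2\geq\|af-f\|_2$. Hence
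$$\|\nu\|_2^2-\|\mu*\nu\|_2^2=\frac12\sum_{a,a'}\mu(a)\mu(a')\|a\nu-a'\nu\|_2^2\geq\frac{\theta^2}{8l^4r^2}\|\nu\|_2^2.$$
Convolution never increases the norm. It follows that $\|\mu^{*t}*\delta_V\|_2^2\leq4r^{-K}$ for $t\geq r^3$ and $r$ large. The left side is $\Prob(wV=w'V)$. Taking $r=\lfloor t^{1/3}\rfloor$ and replacing $K$ by $4K$ gives (\ref{collision}).

Step 2. We show, by induction on $\dim V$ and for all $K$ at once, that $\mu^{*t}(V)\leq t^{-K}$ for $t$ large and $V$ as in Step 1. Let $w,w'$ have law $\mu^{*\lfloor t/2\rfloor}$ and let $v$ have law $\mu^{*\lceil t/2\rceil}$, all independent. By Cauchy--Schwarz,
$$\mu^{*t}(V)^2\leq\Prob(v\in w^{-1}V\cap w'^{-1}V).$$
Since $\mu$ is symmetric, Step 1 with exponent $10K$ shows that the two translates coincide with probability at most $t^{-5K}$. If they differ, their intersection has at most $t^{2K}$ components, each of degree $\leq t^{2K}$ and of dimension $<\dim V$. (It is empty if $\dim V=0$.) By the induction hypothesis with exponent $10K$, each component contains $v$ with probability at most $t^{-5K}$. Thus $\mu^{*t}(V)^2\leq t^{-5K}+t^{-3K}\leq t^{-2K}$.

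Finally, the zero set of $F$ in $G$ has degree at most $lt^K$. We apply Step 2 with exponent $2K+1$ to its components.
\end{proof}

\section{Some counting arguments in finitely generated rings}\label{s:rings}

This section provides elementary substitutes for the arithmetic B\'ezout theorem and for Siegel's lemma, uniformly over all points of the base. Let $B=\Spec R$, where $R$ is a finitely generated $\Lambda$-algebra and a domain of dimension $d\geq1$. Fix generators of $R$. The letter $C$ denotes positive integers which depend only on the fixed data and may change from line to line.

For an integer $E\geq0$, let $R_E\subset R$ be the set of values at the generators of polynomials over $\Lambda$ of degree $\leq E$. If $\Lambda=\Z$, we also require that the sum of the absolute values of the coefficients be at most $2^E$. Then $R_E=-R_E$ and $R_ER_{E'}\subset R_{E+E'}$, and a sum of at most $2^a$ elements of $R_E$ lies in $R_{E+a}$. For an ideal $I$ put
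$$H_I(E)=\begin{cases}\log_2|\text{image of $R_E$ in $R/I$}|&\text{if }\Lambda=\Z,\\ \dim_\Lambda(\text{image of $R_E$ in $R/I$})&\text{if $\Lambda$ is a field.}\end{cases}$$
We write $H_x$ when $I$ is the prime ideal $\mathfrak p_x$ of a point $x$. Note that $H_x(0)\geq1$. When $\Lambda$ is a field, the sets of representatives below are chosen to be linear subspaces, and counting means counting dimensions.

\begin{lem}\label{hilbert}
For all $E\geq1$, all ideals $I$ and all $x\in B$, we have $H_I(E)\leq CE^d$ and $H_x(E)\geq C^{-1}E^{\dim x}$.
\end{lem}

\begin{proof}
If $\Lambda$ is a field or $R$ has positive characteristic, the upper bound is the usual bound for the Hilbert function. Otherwise apply Noether normalization to $R\otimes\Q$. We obtain $z_1,\dots,z_{d-1}\in R$, elements $\omega_1=1,\dots,\omega_h\in R$ and an integer $s\geq1$ such that $\sum_i\Z[z]\omega_i$ is stable under multiplication by $s$ times each generator. Every element of $s^ER_E$ then has the form $\sum P_i(z)\omega_i$, where the $P_i$ have degree $\leq CE$ and integer coefficients of absolute value $\leq2^{CE}$. This gives the upper bound.

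For the lower bound we may assume that $E$ is large in terms of $d$. Put $e=\dim x$. If $\Lambda$ is a field, then $e$ of the generators are algebraically independent modulo $\mathfrak p_x$, and we count monomials in them. If $\Lambda=\Z$ and $\kappa(x)$ has positive characteristic, we count polynomials of degree $\leq E$ in $e$ such generators with coefficients $0$ or $1$. In the remaining case we count polynomials of degree $\leq E$ in $e-1$ such generators with integer coefficients in $[0,2^{E/2}]$.
\end{proof}

\begin{lem}\label{separate}
Let $a\geq1$ and $s\leq2^a$. Let $x_1,\dots,x_s\in B$ and $f_1,\dots,f_s\in R_a$ satisfy $f_i(x_i)\neq0$ and $f_i(x_{i'})=0$ for $i'\neq i$. Put $I=\bigcap\mathfrak p_{x_i}$. Then
$$\sum_iH_{x_i}(E)\leq H_I(E+2a).$$
In particular, if $\dim x_i\geq j$ for all $i$, then $s\leq Ca^{d-j}$.
\end{lem}

\begin{proof}
Let $g_i$ run through representatives of $R_E$ modulo $\mathfrak p_{x_i}$. The sums $\sum f_ig_i$ lie in $R_{E+2a}$ and are distinct modulo $I$. For the last assertion, take $E=a$ and use Lemma \ref{hilbert}.
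\end{proof}

For $y\in B$ of dimension $e$, define
$$\deg(y)=e!\,\liminf_{E\to\infty}H_y(E)/E^e.$$
Then $\deg(y)\geq C^{-1}$ for all $y$, and $\deg(y)\geq1$ if $y$ is closed. The degree of the generic point of $B$ is finite.

\begin{lem}\label{bezout}
Let $f\in R_a$ with $f(y)\neq0$, and let $y_1,\dots,y_s$ be the generic points of $\overline{\{y\}}\cap\{f=0\}$. Then $\sum\deg(y_i)\leq(a+1)\deg(y)$.
\end{lem}

\begin{proof}
We may assume $s\geq1$. Put $e=\dim y$ and $I=\bigcap\mathfrak p_{y_i}$. The $y_i$ have dimension $e-1$, and none of them specializes to another. So Lemma \ref{separate} applies to them for some value of its parameter, and gives
$$(e-1)!\,\liminf H_I(E)/E^{e-1}\geq\sum\deg(y_i).$$
Let $g$ and $g'$ run through representatives of $R_E$ modulo $I$ and modulo $\mathfrak p_y$ respectively. The elements $g+fg'$ are distinct modulo $\mathfrak p_y$. Hence
$$H_y(E+a+1)\geq H_y(E)+H_I(E).$$
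Summing over the multiples $E$ of $a+1$ gives $\deg(y)\geq(a+1)^{-1}\sum\deg(y_i)$.
\end{proof}

\begin{lem}\label{siegel}
Let $y\in B$, $a\geq2$ and $1\leq M\leq2^a$. Consider at most $M/2$ linear forms in $M$ variables with coefficients in $R_a$. Modulo $\mathfrak p_y$ they have a non-trivial common zero with entries in $R_E$, where $E\leq Ca\log a$.
\end{lem}

\begin{proof}
The forms map $R_E^M$ into $R_{E+2a}$. If $H_y(E+2a)<2H_y(E)$, two vectors which are distinct modulo $\mathfrak p_y$ have the same images modulo $\mathfrak p_y$. Their difference is a solution with entries in $R_{E+1}$. If the inequality fails for $E=0,2a,\dots,2a(i-1)$, then $2^i\leq H_y(2ai)\leq C(2ai)^d$. This forces $i\leq C\log a$.
\end{proof}

\section{Intersections of random sections with a closed subset}

In this section we prove the main estimate, Theorem \ref{random}. Strong approximation plays no role here. Let $G$ be a perfect $B$-group of relative dimension $n$, and let $Z\subset G$ be closed.

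\begin{defn}\label{admissible}
A sequence $(\sigma_t)_{t\geq1}$ of independent random elements of $G(B)$ is \emph{admissible} if there are integers $b,l\geq1$ and a finite set $A\subset G(B)$ containing $1$ such that:
\begin{itemize}
\item[(a)] $\sigma_t$ takes its values in $A^{t^b}$;
\item[(b)] for all large $t$, the law of $\sigma_t$ is $\mu_t^{*t}$, where $\mu_t$ is an $l$-measure whose support generates a subgroup dense at every non-closed point of $B$.
\end{itemize}
For $e\geq0$ we put
$$\gamma_{t,e}=v_1\cdots v_e\,\sigma_1\sigma_2\cdots\sigma_t,$$
where $v_1,\dots,v_e$ are further independent copies of $\sigma_t$.
\end{defn}

For Theorem \ref{intro1} one may take $\mu_t$ independent of $t$. The extra freedom is needed only at Archimedean places.

\begin{thm}\label{random}
Let $(\sigma_t)$ be admissible and fix $e\geq\dim B$.
\begin{enumerate}
\item For every $g\in G(B)$, the probability that
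$$\dim\,(g\gamma_{t,e})^{-1}(Z)\leq\max(0,\dim Z-n)$$
tends to $1$ as $t\to\infty$.
\item Suppose that $\dim Z<n$. For every $\eta>0$ there is a finite set $\Sigma\subset|B|$ such that, for every $g\in G(B)$,
$$\limsup_{t\to\infty}\ \Prob\big((g\gamma_{t,e})^{-1}(Z)\not\subset\Sigma\big)\leq\eta.$$
\end{enumerate}
\end{thm}

The important point in (2) is that $\Sigma$ does not depend on $g$.

It suffices to prove the theorem over each member of a finite partition of $B$ into integral locally closed subschemes. By Noetherian induction, we may therefore take $B$ integral and shrink it freely. There is nothing to prove if $B$ is a closed point, if $Z$ is empty, or if $Z=G$. So assume that the generic fibre of $Z$ has codimension $c$ with $1\leq c\leq n$. Then $\dim B-c\leq\dim Z-n$. After spreading out a Noether normalization of this fibre, we may assume for the rest of the section that:
\begin{itemize}
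\item[-] $B=\Spec R$ is as in \S\ref{s:rings}, of dimension $d\geq1$, and $G\subset\SL_{m,R}$;
\item[-] the reduced scheme $Z$ has a finite $B$-morphism to $\mathbf A^{n-c}_B$.
\end{itemize}
The geometric fibres of $G$ have bounded degree. Thus Proposition \ref{escape} applies to $\sigma_t(y)$, uniformly in the non-closed point $y$.

We say that $g\in G(R)$ has \emph{size} $\leq a$ if the entries of $g$ and $g^{-1}$ lie in $R_a$. The size of a product of two elements is at most $m$ plus the sum of their sizes. After increasing $b$, we may assume that $\sigma_t$ and $\gamma_{t,e}$ have size $\leq t^b$ for each fixed $e$ and all large $t$.

By a \emph{translate} of $Z_{\bar x}$ we mean a set $gZ_{\bar x}h$ with $g,h\in G(\overline{\kappa(x)})$.

\begin{lem}\label{aux}
\textup{(1)} For $x\in B$ and $D\geq1$, the restrictions to a translate of $Z_{\bar x}$ of the polynomials of degree $\leq D$ form a space of dimension at most $CD^{n-c}$.

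\textup{(2)} Let $y\in B$ and $N,a\geq2$. Let $g_i,h_i\in G(R)$ have size $\leq a$ for $1\leq i\leq N$. There is a polynomial $F$ of degree $\leq CN^{1/c}$, with coefficients in $R_E$ for some $E\leq CN^{1/c}a\log(Na)$, which is non-zero on $G_y$ and vanishes on $g_iZ_{\bar x}h_i$ for all $i$ and all $x\in\overline{\{y\}}$.
\end{lem}

\begin{proof}
Let $\omega_1=1,\dots,\omega_h$ generate $\cO(Z)$ as a module over $R[z_1,\dots,z_{n-c}]$. Express the product of each matrix entry with each $\omega_i$ in terms of these generators, and iterate. Every monomial of degree $\leq D$ in the entries is then written on $Z$ as $\sum P_i(z)\omega_i$, where the $P_i$ have degree $\leq CD$ and coefficients in $R_{CD}$. We obtain at most $CD^{n-c}$ linear forms, with coefficients in $R_{CD}$, in the coefficients of a polynomial $F$ of degree $\leq D$. Their vanishing over $\overline{\kappa(x)}$ implies that $F$ vanishes on $Z_{\bar x}$. This proves (1), since translations are linear.

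For (2), choose $n$ entries which are algebraically independent on $G_y$. We look for $F$ as a combination of the $M=\binom{D+n}{n}$ monomials of degree $\leq D$ in these entries. Applying the forms above to the polynomials $F(g_iXh_i)$ gives at most $CND^{n-c}$ forms in $M$ unknowns, with coefficients in $R_{CDa}$. Their number is at most $M/2$ for a suitable $D\leq CN^{1/c}$. Now apply Lemma \ref{siegel}.
\end{proof}

For $x\in B$ define
$$p_x(t)=\sup_T\ \Prob\big((\sigma_1\cdots\sigma_t)(x)\in T\big),$$
where $T$ runs through the translates of $Z_{\bar x}$. Multiplying a random element on either side by an independent one cannot increase such a supremum. In particular $\Prob((g\gamma_{t,e})(x)\in Z)\leq p_x(t)$.

We first treat, all at once, the points where $p_x(t)$ is small.

\begin{prop}\label{large}
Put $j=\max(0,d-c+1)$. For all integers $e\geq0$ and $K\geq b$ there is $K'$ such that the following holds for all large $t$. Let $y\in B$ with $\dim y\leq e$, and let $g\in G(R)$ have size $\leq t^K$. Then the probability that there is a point $x$ with
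\begin{equation}\label{bad}
x\in\overline{\{y\}},\qquad\dim x\geq j,\qquad p_x(t)\leq t^{-K'}
\end{equation}
and $(g\gamma_{t,e})(x)\in Z$ is at most $t^{-K}\deg(y)$.
\end{prop}

\begin{proof}
Increasing $K'$ only shrinks the event. If $y$ is closed, any $K'\geq K$ will do. We argue by induction on $e$, and may assume that $e\geq1$ and that $y$ is not closed. Put
$$\lambda=c(K+1),\qquad N=t^{c\lambda},\qquad a=t^{\lambda+K+1},\qquad K_1=\lambda+2K+3.$$
Let $K'\geq K$ be an exponent given by the induction hypothesis for $(e-1,K_1)$.

Let $v$ be a copy of $\sigma_t$ and let $\delta_0,\dots,\delta_N$ be copies of $\gamma_{t,e-1}$, all independent. For each $\gamma\in G(R)$, fix a point $x(\gamma)$ which satisfies (\ref{bad}) and at which $\gamma$ meets $Z$, if there is one. Put $x_i=x(gv\delta_i)$. We have to bound the probability that $x_0$ is defined.

Step 1. Call an index $i$ \emph{isolated} if $x_i$ is defined and some element of $R_a$ is non-zero at $x_i$ but vanishes at every defined $x_{i'}$ with $i'\neq i$. By Lemma \ref{separate}, at most $Ca^{d-j}\leq Ca^{c-1}$ indices are isolated. All indices have the same probability of being isolated. Hence
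$$\Prob(0\text{ is isolated})\leq Ca^{c-1}/N=Ct^{-K-1}.$$

Step 2. By Lemma \ref{aux}(2) there is a polynomial $F$, non-zero on $G_y$, which vanishes on $g^{-1}Z_{\bar x}\delta_i^{-1}$ for $1\leq i\leq N$ and all $x\in\overline{\{y\}}$. We choose it as a function of $\delta_1,\dots,\delta_N$ alone. Its degree is $O(t^\lambda)$, and its coefficients lie in $R_E$ with $E=O(t^{\lambda+K}\log t)$. Thus $f=F(v)$ lies in $R_a$ for large $t$.

By construction, $f$ vanishes at every defined $x_i$ with $i\geq1$. So if $x_0$ is defined and $0$ is not isolated, then $f(x_0)=0$. Moreover $v$ is independent of $F$, so Proposition \ref{escape} gives
$$\Prob(f(y)=0)\leq t^{-K-1}.$$

Step 3. Fix values of $v,\delta_1,\dots,\delta_N$ for which $f(y)\neq0$. Let $y_1,\dots,y_s$ be the generic points of $\overline{\{y\}}\cap\{f=0\}$. They have dimension $\leq e-1$, and $gv$ has size $\leq t^{K_1}$. Apply the induction hypothesis to each $y_i$, with the fixed element $gv$ and the random element $\delta_0$. By Lemma \ref{bezout}, the conditional probability that $x_0$ is defined and $f(x_0)=0$ is at most
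$$t^{-K_1}\sum_i\deg(y_i)\leq t^{-K_1}(a+1)\deg(y)\leq t^{-K-1}\deg(y).$$

Altogether, $x_0$ is defined with probability at most $t^{-K-1}(C+\deg(y))$. Since $\deg(y)\geq C^{-1}$, this is at most $t^{-K}\deg(y)$ for large $t$. None of the lower bounds imposed on $t$ depends on $y$ or $g$.
\end{proof}

Next we count the closed points where $p_x(t)$ is not small.

\begin{prop}\label{small}
Let $\varepsilon>0$. For every large integer $N$ there is a set $\Sigma_N$ of at most $N^{d/c+\varepsilon}$ closed points such that $p_x(t)\leq3/N$ for all $x\in|B|\setminus\Sigma_N$ and all $t\geq N^\varepsilon$.
\end{prop}

\begin{proof}
Put $\varepsilon'=\varepsilon/(d(b+1)+1)$, $r=\lceil N^{\varepsilon'}\rceil$ and $u=\lceil\log_2N\rceil$. For large $N$ we have $r+u\leq2r\leq N^\varepsilon$. For $r<i\leq r+u$, call a closed point $x$ \emph{$i$-special} if there is a union $W_x$ of at most $N$ translates of $Z_{\bar x}$ with $\Prob(\sigma_i(x)\in W_x)\geq1/2$. Let $\Sigma_N$ be the set of points which are $i$-special for some such $i$.

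Step 1. Let $x\in|B|\setminus\Sigma_N$, and let $\nu_i$ be the law of $\sigma_i(x)$. As long as some translate carries mass greater than $1/N$, remove the mass on it. The process stops after at most $N$ steps. Since $x$ is not $i$-special, we get $\nu_i=\alpha_i+\beta_i$, where $\alpha_i$ has total mass at most $1/2$ and $\beta_i$ gives mass at most $1/N$ to every translate.

Expand $\nu_{r+1}*\cdots*\nu_{r+u}$ according to the first position at which a factor $\beta_i$ occurs. The mass of any translate is at most
$$2^{-u}+\frac1N\Big(1+\frac12+\frac14+\cdots\Big)\leq\frac3N.$$
Hence $p_x(t)\leq3/N$ for $t\geq r+u$.

Step 2. Fix $i$ and put $a=\lceil N^{1/c}r^{b+1}\rceil$. Let $y$ be a non-closed point and let $P\subset\overline{\{y\}}$ be a finite set of $i$-special points. We show that some $f\in R_a$ with $f(y)\neq0$ vanishes at $|P|/4$ or more points of $P$.

Put $M=\binom{D+n}{n}$ and $s=\lfloor M/2\rfloor$. By Lemma \ref{aux}(1), we can choose $D\leq CN^{1/c}$ so that the polynomials of degree $\leq D$ restrict on each $W_x$ to a space of dimension at most $s/8$. Let $w_0,\dots,w_s$ be independent copies of $\sigma_i$.

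Apply Lemma \ref{siegel} to the $M$ monomials used in the proof of Lemma \ref{aux}. We get a polynomial $F$ of degree $\leq D$, depending only on $w_1,\dots,w_s$, which is non-zero on $G_y$ and satisfies $F(w_h)\in\mathfrak p_y$ for $1\leq h\leq s$. Its coefficients lie in $R_E$ with $E=O(N^{1/c}r^b\log N)$. So $f=F(w_0)$ lies in $R_a$ for large $N$. Since $D$ is bounded by a fixed power of $i$, Proposition \ref{escape} gives $\Prob(f(y)=0)\leq1/8$.

Let $x\in P$. Call $h\in\{0,\dots,s\}$ isolated if $w_h(x)\in W_x$ and some polynomial of degree $\leq D$ over $\overline{\kappa(x)}$ is non-zero at $w_h(x)$ but vanishes at $w_{h'}(x)$ for all $h'\neq h$. The polynomials attached to the isolated indices are linearly independent on $W_x$. So at most $s/8$ indices are isolated, and by symmetry $0$ is isolated with probability at most $1/8$. If $w_0(x)\in W_x$ and $0$ is not isolated, then $f(x)=0$. Therefore
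$$\Prob\big(f(x)=0\text{ and }f(y)\neq0\big)\geq\frac12-\frac18-\frac18=\frac14.$$
Summing over $x\in P$ gives the required $f$.

Step 3. By Step 2, Lemma \ref{bezout} and induction on $\dim y$, every finite set of $i$-special points in $\overline{\{y\}}$ has at most $(4(a+1))^{\dim y}\deg(y)$ elements. Taking for $y$ the generic point of $B$, we obtain $|\Sigma_N|\leq Cua^d\leq N^{d/c+\varepsilon}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
Apply Proposition \ref{large} with $K=b$ to the generic point of $B$, and let $K'$ be the resulting exponent. By Lemma \ref{aux}(1), each translate of $Z_{\bar x}$ lies in the zero set of a polynomial of bounded degree which is non-zero on $G_{\bar x}$. Proposition \ref{escape} for $\sigma_t$ therefore gives $p_x(t)\leq t^{-K'}$ for all non-closed $x$, once $t$ is large. So, with probability tending to $1$, the section $g\gamma_{t,e}$ meets $Z$ at no point of dimension greater than $\max(0,d-c)$. This proves (1).

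In (2) we have $c>d$, so $j=0$. It remains to treat the closed points with $p_x(t)>t^{-K'}$. Apply Proposition \ref{small} with
$$\varepsilon=\min\Big(\frac1{2c},\frac1{K'+1}\Big),\qquad\text{so that}\qquad\frac dc+\varepsilon\leq1-\frac1{2c}.$$
Put $\Sigma=\Sigma_{2^{i_0}}$ for a large integer $i_0$, and let $t\geq\max(6,2^{i_0})$. Let $x\notin\Sigma$ be closed with $p_x(t)>t^{-K'}$. Then $p_x(t)\leq3\cdot2^{-i_0}$, so there is $i>i_0$ with
$$3\cdot2^{-i}<p_x(t)\leq6\cdot2^{-i}.$$
We have $2^i<6t^{K'}\leq t^{K'+1}$, hence $t\geq2^{i\varepsilon}$. It follows that $x\in\Sigma_{2^i}$. The sum of $p_x(t)$ over all these $x$ is therefore at most
$$\sum_{i>i_0}6\cdot2^{-i}|\Sigma_{2^i}|\leq6\sum_{i>i_0}2^{-i/(2c)}.$$
This is at most $\eta$ for a choice of $i_0$ which does not involve $g$.
\end{proof}

\section{Finitely generated subgroups which are dense in the fibres}

In this section we show that residually dense subgroups contain admissible sequences. Some care is needed, because twists by Frobenius can make Zariski density fail along infinitely many subvarieties of the base.

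\begin{prop}\label{fg}
Let $G$ be a perfect $B$-group. Every residually dense subgroup $\Gamma\subset G(B)$ contains a finitely generated subgroup which is dense at all non-closed points of $B$.
\end{prop}

\begin{proof}
By Noetherian induction, we may assume that $B$ is integral of positive dimension, and it suffices to treat a non-empty open subset of $B$.

The radical of a perfect group over an algebraically closed field is unipotent. So, after shrinking $B$, there is a finite surjective morphism $B'\to B$, with $B'$ integral and affine, over which we have the following data.
\begin{itemize}
\item[-] A closed embedding $G_{B'}\subset\SL_m$.
\item[-] Split simple adjoint groups $Q_1,\dots,Q_s$ over $\Z$, embedded by their adjoint representations, and a homomorphism $\rho=(\rho_i)$ from $G_{B'}$ to $Q=\prod Q_i$. On each geometric fibre, $\rho$ is surjective and its kernel has unipotent identity component.
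\item[-] A subtorus of $G_{B'}$ of dimension equal to the rank of $Q$. It is a maximal torus in every fibre.
\end{itemize}
It suffices to find a subgroup dense at the non-closed points of a non-empty open subset of $B'$, and we shrink $B'$ freely. If $B'$ has generic characteristic $0$, we may assume that the adjoint representations of the $Q_i$ are irreducible in all its residue characteristics.

Let $\tau_i$ be the trace on $Q_i$. It is non-constant in every characteristic, because the roots are distinct non-trivial characters. We write $\tau_i(\gamma)\in\cO(B')$ for $\tau_i(\rho_i(\gamma))$. For $x\in B'$, let $\Lambda_x$ be the subfield of $\kappa(x)$ generated by the image of $\Lambda$.

Step 1. We show that there are a finite set $\mathcal T\subset\Gamma$ and an integer $\Delta$ such that, after shrinking $B'$,
\begin{equation}\label{traces}
\big[\kappa(x):\Lambda_x(\tau_i(\gamma)(x):\gamma\in\mathcal T)\big]\leq\Delta\qquad\text{for all $i$ and all }x\in B'.
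\end{equation}
Fix $i$, and let $L_0$ be the subfield of the function field of $B'$ generated by $\Lambda$ and all the $\tau_i(\gamma)$. Finitely many traces suffice to generate it. A generically finite dominant morphism is finite over an open subset of its target. So it is enough to show that the function field of $B'$ is algebraic over $L_0$.

Suppose it is not. After shrinking, there is a faithfully flat morphism $B'\to B_0$ with fibres of positive dimension, where $B_0$ is an affine model of $L_0$. By faithful flatness, all the $\tau_i(\gamma)$ lie in $\cO(B')\cap L_0=\cO(B_0)$. In a fibre over a closed point, choose a closed point $x$ and a non-closed point $y$. Let $x_1\in B$ be the image of $x$, and let $\Gamma_1$ be the kernel of $\Gamma\to G(\kappa(x_1))$.

For $\gamma\in\Gamma_1$, the function $\tau_i(\gamma)-\tau_i(1)$ vanishes at $x$, hence at $y$. But $\Gamma_1$ is residually dense over $B\setminus\{x_1\}$, so it is dense at $y$ by Lemma \ref{zariski}. Thus $\tau_i$ is constant on $Q_i$ over $\kappa(y)$, a contradiction.

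Step 2. We show that there is $D$ with the following property. Let $x\in B'$ be non-closed, and let $H\subsetneq G_{\bar x}$ be a closed subgroup containing the image of $\mathcal T$. Then some polynomial of degree $\leq D$ vanishes on $H$ and is non-zero on $G_{\bar x}$. Below, ``bounded'' means bounded independently of $x$ and $H$. It suffices to find such a polynomial on $Q$ vanishing on $\rho(H)$, when this is possible. There are three cases.

(i) Suppose that $H_i=\rho_i(H)\neq Q_i$ for some $i$. Assume first that $\dim H_i>0$. If $B'$ has generic characteristic $0$, then $H_i$ lies in the stabilizer of $\mathrm{Lie}(H_i)$, which is a proper subgroup defined by linear equations. If $B'$ has characteristic $p>0$, embed all its residue fields in one algebraically closed field. By Liebeck and Seitz \cite{LS}, a simple algebraic group over this field has only finitely many conjugacy classes of maximal closed subgroups of positive dimension. The group $H_i$ lies in such a subgroup, namely the normalizer of the identity component of a proper closed overgroup of largest dimension. These subgroups have bounded degree.

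Now assume that $H_i$ is finite. If $\kappa(x)$ had characteristic $p>0$, the traces in (\ref{traces}) would be algebraic over $\F_p$, and $x$ would be closed. So the characteristic is $0$. By Jordan's theorem, $H_i$ has an abelian subgroup of bounded index. Hence $H_i$ lies in boundedly many cosets of the centralizer of a non-trivial element of $Q_i$. This centralizer is a proper subgroup defined by linear equations.

(ii) Suppose that $\rho(H)\neq Q$ but $\rho_i(H)=Q_i$ for all $i$. The groups $Q_i(\overline{\kappa(x)})$ are simple and non-abelian. By Goursat's lemma, the image $H'$ of $H$ in some $Q_i\times Q_{i'}$ with $i\neq i'$ is the graph of an isomorphism of abstract groups. So $H'$ is a simple algebraic group, and both projections are isogenies.

Let $T$ be a maximal torus of $H'$ and let $p$ be the characteristic exponent of $\kappa(x)$. By the description of isogenies on root data \cite[\S9.6]{Spr}, there is a bijection $\alpha\mapsto\alpha'$ from the roots of $Q_i$ to those of $Q_{i'}$ such that $\alpha=q_\alpha\alpha'$ in $X^*(T)\otimes\Q$. Here $q_\alpha\in p^{\Z}$ is constant on orbits of the Weyl group. Ratios of root lengths are at most $\sqrt3$ in both systems, so $q_\alpha/q_\beta\leq3$ for all $\alpha,\beta$. In particular the $q_\alpha$ take one value or two consecutive values in $p^{\Z}$. After exchanging $i$ and $i'$ if necessary, we have $q=\min q_\alpha\geq1$, and $m_\alpha=q_\alpha/q\in\{1,2,3\}$.

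Let $\chi$ be the integral combination of characters of Weyl modules of $Q_{i'}$ whose restriction to the torus is $\mathrm{rank}(Q_{i'})+\sum_\alpha(\alpha')^{m_\alpha}$. It belongs to a fixed finite set of functions defined over $\Z$. The class functions $\tau_i$ and $\chi^q$ agree on $T$, hence on $H'$.

If $q>1$, it follows that the traces in (\ref{traces}) are $q$-th powers in $\kappa(x)$. In this case $\kappa(x)$ is finitely generated of positive transcendence degree over $\Lambda_x$, so
$$q\leq[\kappa(x):\Lambda_x\kappa(x)^q]\leq\Delta.$$
Thus $\tau_i-\chi^q$ has bounded degree. It is non-zero on $Q_i\times Q_{i'}$, as required.

(iii) Suppose that $\rho(H)=Q$. Then $H$ has the same rank as $G_{\bar x}$, so it contains a maximal torus of $G_{\bar x}$. These tori are all conjugate and have bounded degree. The subgroup $H'$ generated by the maximal tori of $H$ is a product of at most $2n$ of them (see the proof of \cite[Proposition 2.2]{Bor}), so it has bounded degree. A perfect group is generated by its maximal tori, so $H'$ is not normal in $G_{\bar x}$. Hence $H$ lies in the normalizer of $H'$, which is a proper subgroup defined by equations of bounded degree.

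Step 3. Choose monomials which form a basis of the polynomial functions of degree $\leq D$ on the generic fibre of $G_{B'}$. After shrinking $B'$, they span these functions on every fibre. By Lemma \ref{zariski}, there are equally many elements of $\Gamma$ at which the matrix of their values has non-zero determinant. Add these elements to $\mathcal T$ and invert the determinant. Then, at every point $x$, a polynomial of degree $\leq D$ which vanishes on $\mathcal T$ vanishes on $G_{\bar x}$. By Step 2, the group generated by $\mathcal T$ is dense at every non-closed point.
\end{proof}

\section{Arithmetic purity for perfect groups}

We now combine Theorem \ref{random} with approximation at the points of $\Sigma$. Let $G$ be a perfect $B$-group of relative dimension $n$, let $Z\subset G$ be closed, and put $U=G\setminus Z$.

\begin{prop}\label{combine}
Assume that $\dim Z<n$ and that $U(\kappa(x))\neq\emptyset$ for all $x\in|B|$. Let $\mathcal A\subset G(B)$ be a residually dense subset, $(\sigma_t)$ an admissible sequence, and $e\geq\dim B$. Then there are $g\in\mathcal A$ and a value $\gamma$ of some $\gamma_{t,e}$ such that $g\gamma\in U(B)$.
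\end{prop}

\begin{proof}
We claim that there is $c_0>0$ with the following property. For every finite $\Sigma\subset|B|$ there is a random element $g$ of $\mathcal A$ such that, for each $h\in G(B)$, the section $gh$ avoids $Z$ over $\Sigma$ with probability at least $c_0$.

Suppose that $\Lambda$ is $\Z$ or a finite field. Choose $g$ with uniformly distributed image in $\prod_{x\in\Sigma}G(\kappa(x))$, and put
$$c_0=\prod_{x\in|B|}\Big(1-\frac{|Z_x(\kappa(x))|}{|G(\kappa(x))|}\Big).$$
Each factor is positive. By (\ref{nori}), the sum of the fractions is at most $2^n\sum_{z\in|Z|}|\kappa(z)|^{-n}$. This is finite, because the zeta function of $Z$ converges to the right of $\dim Z$ (see \cite{Ser}). Hence $c_0>0$.

Suppose that $\Lambda$ is an infinite field, and let $x\in\Sigma$. There is a space of functions on $G_x$, of finite dimension $M$, which contains a non-zero function vanishing on any given right translate of $Z_x$ by a rational point. By Lemma \ref{points} we can choose successively infinitely many points of $G(\kappa(x))$, any $M$ of which impose independent conditions on this space. Each translate contains fewer than $M$ of them. Choose $g$ so that the $g(x)$, for $x\in\Sigma$, are uniformly distributed on sufficiently long initial segments of these sequences. The claim then holds with $c_0=1/2$.

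Now let $\Sigma$ be given by Theorem \ref{random}(2) for $\eta=c_0/2$. Take $g$ as in the claim, independent of $\gamma_{t,e}$. Since $g$ takes finitely many values, $\liminf_t\Prob(g\gamma_{t,e}\in U(B))\geq c_0/2$.
\end{proof}

\begin{thm}\label{main}
Let $\Gamma\subset G(B)$ be a residually dense subgroup.
\begin{enumerate}
\item There is $\gamma\in\Gamma$ with $\dim\gamma^{-1}(Z)\leq\max(0,\dim Z-n)$.
\item If $\dim Z<n$ and $U(\kappa(x))\neq\emptyset$ for all $x\in|B|$, then $\Gamma\cap U(B)\neq\emptyset$.
\item If $\dim Z<n$ and $\Gamma$ is dense in $\prod_{x\in|B|}G(\hO_x)$, then $\Gamma\cap U(B)$ is dense in $\prod_{x\in|B|}U(\hO_x)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $A\ni1$ be a finite symmetric generating set of the subgroup given by Proposition \ref{fg}. Let $\sigma_t$ be a product of $t$ independent uniformly distributed elements of $A$. This defines an admissible sequence in $\Gamma$. Now (1) follows from Theorem \ref{random}(1), and (2) follows from Proposition \ref{combine} with $\mathcal A=\Gamma$.

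For (3), let $(u_x)\in\prod U(\hO_x)$, let $P\subset|B|$ be finite, and let $r\geq1$. Choose $g_0\in\Gamma$ congruent to $u_x$ modulo $\mathfrak m_x^r$ for all $x\in P$. Let $\Gamma'$ be the kernel of $\Gamma\to\prod_{x\in P}G(\hO_x/\mathfrak m_x^r)$. Since $\Gamma$ is dense and $G$ is smooth, $\Gamma'$ is residually dense over $B\setminus P$. Apply (2) over $B\setminus P$ to the translate $g_0^{-1}\cdot Z$. We obtain $\gamma\in\Gamma'$ such that $g_0\gamma$ avoids $Z$ outside $P$. At each $x\in P$, this section is congruent to $u_x$ modulo $\mathfrak m_x^r$. In particular it lies in $U(B)$.
\end{proof}

\begin{thm}\label{fields}
Let $k$ be a number field or the function field of a curve over a field, and let $S\neq\emptyset$ be a finite set of places. Let $G$ be a perfect $k$-group satisfying strong approximation off $S$. Then every open subset $U\subset G$ with $\codim(G\setminus U,G)\geq2$ satisfies strong approximation off $S$.
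\end{thm}

\begin{proof}
Step 1. Every non-empty open subset of $U(\A_k^S)$ contains a non-empty open set
$$W=\prod_{v\in P}W_v\times\prod_{v\notin P\cup S}\mathcal U(\cO_v)$$
of the following kind. The set $P$ is finite and disjoint from $S$, and $P\cup S$ contains the Archimedean places. The group $G$ extends to a perfect group $\mathcal G$ over the spectrum $B$ of the ring of $(P\cup S)$-integers. Finally, $\mathcal U$ is the complement in $\mathcal G$ of the closure of $G\setminus U$. This closure has dimension less than $n=\dim G$, and $\mathcal U(\kappa(x))\neq\emptyset$ for all $x\in|B|$.

By strong approximation, some element of $\mathcal G(B)$ lies in $W_v$ for all $v\in P$. After translating by it, we may assume that $1\in W_v$ for $v\in P$. For each non-Archimedean $v\in P$ choose an open subgroup of $G(k_v)$ contained in $W_v$. Let $\Gamma$ be the group of elements of $\mathcal G(B)$ which lie in all these subgroups.

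Let $G_\infty$ and $W_\infty$ be the products of the $G(k_v)$ and of the $W_v$ over the Archimedean places in $P$. By strong approximation, $\Gamma\cap O$ is residually dense for every non-empty open set $O\subset G_\infty$. If $P$ has no Archimedean place, we conclude by Theorem \ref{main}(2). Otherwise, choose an open neighbourhood $O$ of $1$ with $O\cdot O\subset W_\infty$. By Proposition \ref{combine} with $\mathcal A=\Gamma\cap O$, it suffices to construct an admissible sequence in $\Gamma$ such that every $\gamma_{t,1}$ takes its values in $O$.

Step 2. We use the contraction of commutators, as in Zassenhaus's lemma. Embed $G$ in $\SL_m$, and let $\|\cdot\|$ be the maximum of the operator norms at the Archimedean places in $P$. If $\|g-1\|$ and $\|h-1\|$ are at most $1/2$, then
$$\|[g,h]-1\|\leq8\|g-1\|\,\|h-1\|.$$
The elements $g\in\Gamma$ with $\|g-1\|<1/16$ generate a residually dense group. By Proposition \ref{fg}, a finite set $A_0$ of them generates a Zariski dense subgroup of $G$. Put $A=A_0\cup A_0^{-1}\cup\{1\}$.

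Let $\rho_j:G_{\bar k}\to Q_j$ be the finitely many simple adjoint quotients. Since $Q_j$ has trivial centre, we can choose inductively $h_{j,0}\in A_0$ and $h_{j,i+1}=[a,h_{j,i}]$, with $a\in A_0$ depending on $i$ and $j$, so that $\rho_j(h_{j,i})\neq1$ for all $i$. Then
$$h_{j,i}\in A^{4^i}\qquad\text{and}\qquad\|h_{j,i}-1\|\leq2^{-i-4}.$$
For large $i$, the element $\rho_j(h_{j,i})$ has infinite order. Indeed, its eigenvalues are algebraic numbers of bounded degree which tend to $1$ in a fixed complex embedding. If they are roots of unity, they are eventually all equal to $1$. A non-trivial unipotent element has infinite order in characteristic $0$.

Let $A_i'$ consist of $1$ and all the elements $gh_{j,i}^{\pm1}g^{-1}$ with $g\in A^n$ and $j$ arbitrary. Apply Lemma \ref{normal} to the identity component of the Zariski closure of each $\langle h_{j,i}\rangle$. For large $i$, the Zariski closure of $\langle A_i'\rangle$ then contains a connected normal subgroup with non-trivial image in every $Q_j$. The quotient by this subgroup is solvable and perfect, hence trivial. So $A_i'$ generates a Zariski dense subgroup.

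Fix a large $t_1$, and put $\sigma_t=1$ for $t<t_1$. For $t\geq t_1$, let $\sigma_t$ be a product of $t$ independent uniformly distributed elements of $A_i'$, where $i=\lceil3\log_2t\rceil$. The sets $A_i'$ have bounded cardinality and $\sigma_t\in A^{t^8}$, so the sequence is admissible. Each factor of $\sigma_t$ is at distance $O(t^{-3})$ from $1$. The sum of these distances over all factors of $\gamma_{t,1}$ is thus $O(1/t_1)$, uniformly in $t$. Hence $\gamma_{t,1}$ lies in the chosen neighbourhood of $1$ if $t_1$ is large enough.
\end{proof}

\section{Arithmetic purity for homogeneous spaces}

Strong approximation for a homogeneous space may be obstructed. In this section we show that removing a small closed subset creates no new obstruction, whatever the stabilizers are.

\begin{thm}\label{homog}
\textup{(1)} Let $G$ be a perfect $B$-group such that $G(B)$ is dense in $\prod_{x\in|B|}G(\hO_x)$. Let $X$ be a smooth separated $B$-scheme of finite type and relative dimension $r$, with an action of $G$ which is transitive on geometric fibres. Let $U\subset X$ be open with $\dim(X\setminus U)<r$. Then every point of $\prod_{x\in|B|}U(\hO_x)$ in the closure of $X(B)$ lies in the closure of $U(B)$.

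\textup{(2)} Let $k,S,G$ be as in Theorem \ref{fields}. Let $X$ be a homogeneous space of $G$, and let $U\subset X$ be open with $\codim(X\setminus U,X)\geq2$. If a point of $U(\A_k^S)$ lies in the closure of $X(k)$ in $X(\A_k^S)$, then it lies in the closure of $U(k)$ in $U(\A_k^S)$.
\end{thm}

\begin{proof}
(1) For $x\in|B|$ and $\xi_x\in X(\kappa(x))$, the set of $g\in G_{\bar x}$ with $g\xi_x\notin U$ is a proper closed subset. These sets are fibres of one closed subset of $G\times_BX$. So their degrees are bounded, for embeddings of $G$ in $\SL_m$ over the members of a stratification of $B$. By Lemma \ref{points}, there is a finite set $P_0\subset|B|$ such that
\begin{equation}\label{orbit}
\text{for $x\notin P_0$, every orbit of $G(\kappa(x))$ in $X(\kappa(x))$ meets $U$.}
\end{equation}
Let $P\supset P_0$ be finite. Choose $\xi\in X(B)$ close to the given point at the points of $P$, and let $U'\subset G$ be the inverse image of $U$ under $g\mapsto g\xi$. The fibres of this map have dimension $n-r$, so $\dim(G\setminus U')<n$.

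We have $1\in U'(\hO_x)$ for $x\in P$. For the other $x$, we have $U'(\hO_x)\neq\emptyset$ by (\ref{orbit}) and smoothness. Theorem \ref{main}(3) gives $\gamma\in U'(B)$ as close to $1$ as we wish at the points of $P$. The section $\gamma\xi\in U(B)$ is the required approximation.

(2) Consider a neighbourhood $W=\prod_{v\in P}W_v\times\prod_{v\notin P\cup S}\mathcal U(\cO_v)$ of the given point. Enlarging $P$, we may assume that $G$, $X$, $U$ and the action extend to models $\mathcal G,\mathcal X,\mathcal U$ over the $(P\cup S)$-integers, and that (\ref{orbit}) holds for these models at all $v\notin P\cup S$. By hypothesis there is $\xi\in X(k)$ in $\prod_{v\in P}W_v\times\prod_{v\notin P\cup S}\mathcal X(\cO_v)$.

The inverse image $U'$ of $U$ under $g\mapsto g\xi$ has complement of codimension at least $2$ in $G$. As in (1), the inverse image of $W$ in $U'(\A_k^S)$ is open and non-empty. It contains a rational point $\gamma$ by Theorem \ref{fields}, and then $\gamma\xi\in U(k)\cap W$.
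\end{proof}

\section{Examples}\label{s:ex}

We first recall two sources of groups to which Theorem \ref{main} applies in every dimension. We then show that two of its hypotheses are necessary.

\begin{ex}\label{split}
Let $R$ be any finitely generated $\Lambda$-algebra, and let $G$ be a non-trivial split semi-simple simply connected group. Over an Artinian quotient of $R$, the group of points of $G$ is generated by root elements, and these lift to $R$. So $G(R)$ is dense in $\prod_xG(\hO_x)$. Hence $U(R)$ is dense in $\prod_xU(\hO_x)$ for every open $U\subset G_R$ whose complement has dimension less than the relative dimension of $G$.
\end{ex}

\begin{ex}
Let $G$ be an almost simple simply connected group over an algebraically closed field of characteristic different from $2$ and $3$. Let $\Gamma$ be a finitely generated Zariski dense subgroup, and let $R$ be the ring generated by its adjoint traces. Weisfeiler \cite{Weis} proved that there are a non-zero $f\in R$, a model $\mathcal G$ of $G$ over $R_f$, and a subgroup $\Gamma'$ of $\Gamma\cap\mathcal G(R_f)$ which is dense in the points of $\mathcal G$ over the profinite completion of $R_f$. After a further localization, $\mathcal G$ is semi-simple, and Theorem \ref{main} applies to $\Gamma'$. Here $R$ may have any positive dimension, and the generic fibre of $\mathcal G$ may be anisotropic.
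\end{ex}

\begin{ex}
The codimension $d+1$ cannot be lowered for any $d\geq1$. Let $B=\Spec\Z[u_1,\dots,u_{d-1}]$ and $G=\SL_2$, which satisfies strong approximation by Example \ref{split}. The closed subset
$$Z=\{u_1=\dots=u_{d-1}=g_{11}=0\}$$
has codimension $d$, and its complement $U$ contains the identity section. Every $g\in U(B)$ satisfies $g_{11}(0,\dots,0)=\pm1$. So no element of $U(B)$ reduces to $\mathrm{diag}(2,3)$ at the closed point $(5,u_1,\dots,u_{d-1})$. Hence $U(B)$ is not dense in $\prod_xU(\hO_x)$.
\end{ex}

\begin{ex}
Theorem \ref{main} fails without perfectness. Let $B=\Spec\F_p[u]$ and $G=\mathbb G_a^2$, and let $Z$ be the zero section. Enumerate the basic congruence neighbourhoods $O_1,O_2,\dots$ in $\prod_xG(\hO_x)$, and put $\Gamma_0=0$.

Given a finite subgroup $\Gamma_i\subset G(B)$, choose distinct closed points $x_\delta$, for $\delta\in\Gamma_i$, at which $O_{i+1}$ imposes no condition. By the Chinese remainder theorem, there is $\gamma\in G(B)\cap O_{i+1}$ such that $\gamma+\delta$ vanishes at $x_\delta$ for every $\delta$. Put $\Gamma_{i+1}=\Gamma_i+\F_p\gamma$. The union of the $\Gamma_i$ is dense in $\prod_xG(\hO_x)$, and yet each of its elements meets $Z$.
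\end{ex}

\end{document}
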